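\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Sharp remainders in Bergman kernel asymptotics for positive line bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every smooth positively curved metric on a line bundle $L$ we bound the remainders in the expansion of the Bergman kernel of $L^k$, from above and from below, by the Taylor coefficients of the metric. Consequently the expansion on the diagonal characterizes analytic, Gevrey and Denjoy--Carleman regularity. We also find how far from the diagonal the expansion describes the kernel, and we disprove Zelditch's conjecture that exponential off-diagonal decay forces analyticity.
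\end{abstract}

\maketitle

\section{Introduction}

Throughout, $X$ is a compact complex manifold of dimension $n$. It carries a holomorphic line bundle $L$ with a hermitian metric, locally $e^{-\phi}$, such that $\omega=\frac i2\partial\dbar\phi$ is a K\"ahler form. Sections of $L^k$ are measured in $L^2$ with the volume form $\omega_n=\omega^n/n!$. We write $P_k$ for the orthogonal projection onto $H^0(X,L^k)$ and $K_k(x,y)$ for its kernel, which is holomorphic in $x$ and $\bar y$. We put
\[
|K_k(x,y)|_{k\phi}=|K_k(x,y)|e^{-k(\phi(x)+\phi(y))/2},\qquad B_k(x)=(\pi/k)^n|K_k(x,x)|_{k\phi}.
\]
For smooth $\phi$, Catlin \cite{Ca} and Zelditch \cite{Z} proved that $B_k\sim 1+b_1/k+b_2/k^2+\cdots$ in $C^\infty$. The main theorem of Berman, Berndtsson and Sj\"ostrand \cite{BBS} states that near the diagonal
\begin{equation}\label{bbs}
\Big|K_k(x,y)-(k/\pi)^ne^{k\psi(x,\bar y)}\sum_{m<N}b_m(x,\bar y)k^{-m}\Big|_{k\phi}\le C_Nk^{n-N},
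\end{equation}
where $\psi$ and the $b_m$ are almost holomorphic extensions. The constants $C_N$ are left unspecified. They decide how accurate the expansion can be made, and how far from the diagonal its main term dominates the error.

For real analytic $\phi$ one can take $C_N=C^NN!$. This is due to Rouby, Sj\"ostrand and V\~u Ng\d{o}c \cite{RSV} and to Deleporte \cite{De}; see also \cite{Cha,DHS,HX2}, and \cite{LL} for earlier work on the diagonal. For $\phi$ in the Gevrey class $G^s$, Xiong and Xu \cite{XX}, improving on \cite{Xu}, obtained coefficients of size $C^mm!^{2s-1}$ and an error $\exp(-ck^{1/(2s-1)})$. They showed by an example that $2s-1$ cannot be lowered. For general Denjoy--Carleman classes, Hezari and Xu \cite{HX1} proved upper bounds for $K_k$ and conjectured the range in which the asymptotics hold. In the converse direction we know only of Christ's theorem \cite{C2}, recalled below.

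The purpose of this paper is to treat each metric individually, in both directions. In a fixed atlas, let $\mu_q\ge1$ be the least number such that
\[
|\partial^\alpha\phi|\le\alpha!\,\mu_q^{|\alpha|-2}\qquad\text{for } 3\le|\alpha|\le q+2 .
\]
Thus $\phi$ is real analytic exactly when $\mu_q$ is bounded. We first prove (Theorem \ref{main}) that \eqref{bbs} holds with
\[
C_N=C^NN!\,\mu_{2N}^{2N}
\]
for $|x-y|\le c/\mu_{2N}$, the extensions being computed from the Taylor polynomial of $\phi$ at $x$. Farther out $K_k$ itself obeys this bound. Only $2N+2$ derivatives are needed, and only at $x$.

This estimate is sharp for every metric and every $N$, already on the diagonal. Let
\[
R_N=\sup_{k\ge1,\ x\in X}k^N\Big|B_k(x)-\sum_{m<N}b_m(x)k^{-m}\Big|,\qquad
\nu_N=\max\Big(1,\max_{1\le j\le N}(R_j/j!)^{1/2j}\Big).
\]
We show (Theorem \ref{converse}) that
\begin{equation}\label{two}
C^{-1}\mu_{2N-1}\le\nu_N\le C\mu_{2N}\qquad\text{for all }N\ge1 .
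\end{equation}
For instance, $\phi$ is real analytic if and only if $R_N\le C^NN!$, and $\phi\in G^s$ if and only if $R_N\le C^NN!^{2s-1}$.

Next, for smooth non-analytic $\phi$ define $r_k$ by
\begin{equation}\label{rk}
\min_{q\ge1}(\mu_qr_k)^q=e^{-kr_k^2}.
\end{equation}
The optimally truncated expansion holds for $d(x,y)\le\delta r_k$ with relative error $O(e^{-\delta kr_k^2})$ (Corollary \ref{opt}). This proves the conjecture of Hezari and Xu, up to a constant factor in the radius. The range cannot be enlarged for any metric: for infinitely many $k$ the kernel has a zero with $d(x,y)\le Cr_k$ (Theorem \ref{zeros}).

Finally, Zelditch conjectured that $K_k$ decays exponentially away from the diagonal only if $\phi$ is real analytic. Christ \cite{C2} records the conjecture and proves it for weights on $\C^n$ that depend only on $\Re z$. We show that it fails on every polarized manifold (Theorem \ref{zel}).

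The direct estimate follows the scheme of \cite{BBS}: a local reproducing formula, negligible amplitudes, and H\"ormander's estimate. We solve for the amplitude by a division that costs no derivative, which gives uniform analytic bounds in a few lines. Replacing a smooth metric by an analytic one on a shrinking ball is an idea of Christ \cite{C1}, made quantitative in \cite{HX1}. For the lower bound in \eqref{two} we recover the Borel transform of the expansion from finitely many of the kernels $K_k$, and read off $\phi$ from its zero set. An iteration in the style of Campanato then gives the right number of derivatives. Taking the logarithm of a zero-free function to gain regularity is the mechanism of \cite{C2}; in Section \ref{s:zeros} we apply it to $K_k$ itself.

\section{The local Bergman kernel}\label{s:local}

We fix finitely many charts with frames of $L$, each defined near the closed ball $|x|\le4$, such that the unit balls cover $X$. Base points $p$ always satisfy $|p|\le2$, and the numbers $\mu_q$ refer to real partial derivatives on these balls. The constants $C,c>0$ may change from line to line, but never depend on $k$ or on the order of the expansion. Up to Corollary \ref{upper} they depend only on the atlas, on the $C^2$ norms of the local weights and on a lower bound for $\omega$. After that they may depend on $\phi$.

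We polarize functions of $x\in\C^n$ to functions of $(x,z)\in\C^{2n}$, and call the points $z=\bar x$ \emph{real}. Let $\zeta$ be the linear coordinate in which these form $\R^{2n}$, so that $|\zeta|^2=(|x|^2+|z|^2)/2$. We write $D(R)$ for the polydisc of radius $R$ in $(x,z)$, $\B$ for the unit ball of $\C^n$, and $dV$ for Lebesgue measure. The cut-off function $\chi\in C_0^\infty(\B)$ equals $1$ for $|y|\le1/2$.

\subsection{The phase}
Let $\Psi$ be holomorphic and satisfy
\begin{equation}\label{flat}
|\Psi(x,z)-x\cdot z|\le\eps_0\quad\text{on }D(10),
\end{equation}
where $\eps_0$ is a small dimensional constant. We call $\Psi$ \emph{hermitian} if $\overline{\Psi(x,\bar y)}=\Psi(y,\bar x)$. In that case $\Phi(y)=\Psi(y,\bar y)$ is real, and Cauchy's estimates give
\begin{equation}\label{gauss}
-2|x-y|^2\le2\Re\Psi(x,\bar y)-\Phi(x)-\Phi(y)\le-\tfrac12|x-y|^2,\qquad x,y\in\B .
\end{equation}
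As in \cite{BBS}, let $\theta(x,y,z)=\int_0^1\Psi_x(sx+(1-s)y,z)\,ds$, so that $\theta\cdot(x-y)=\Psi(x,z)-\Psi(y,z)$. We also put
\[
\Delta=\det\theta_z,\qquad g=\Psi_z(x,z)-\Psi_z(y,z).
\]

\subsection{The amplitude}

\begin{lem}\label{amp}
Let $\Psi$ satisfy \eqref{flat}, let $J(y,z)$ be holomorphic on $D(9)$ with $1/2\le|J|\le2$, and let $t$ stand for one of the variables $x,y$. On the unit polydisc there are holomorphic functions $b_m(t,z)$, $F_m(x,y,z)$ and vectors $V_m(x,y,z)$ such that
\[
F_0=\Delta,\qquad b_mJ-F_m=g\cdot V_m,\qquad F_{m+1}=\dv_zV_m,
\]
and $|b_m|+|F_m|+|V_m|\le C^{m+1}m!$. They depend holomorphically on any holomorphic parameter in $\Psi$ and $J$.
\end{lem}

\begin{proof}
Since $g$ is close to $x-y$, we may use $(t,g,z)$ as coordinates, and $g=0$ means $x=y$. For $1\le s\le2$ let $\|\cdot\|_s$ be the supremum norm on
\[
\Omega_s=\{|t_j|<s,\ |g_j|<3s,\ |z_j|<s\}.
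\]
The set $\Omega_1$ contains the unit polydisc in $(x,y,z)$, and on $\Omega_2$ we have $|x_j|,|y_j|<9$. Any holomorphic $F$ can be written $F=F|_{g=0}+g\cdot TF$, where
\[
(TF)_j=\big(F(g_1,\dots,g_j,0,\dots,0)-F(g_1,\dots,g_{j-1},0,\dots,0)\big)/g_j .
\]
By the maximum principle $\|(TF)_j\|_s\le\|F\|_s$, so the division does not shrink the domain. Define
\[
b_m=(F_m/J)|_{g=0},\qquad V_m=T(b_mJ-F_m).
\]
Then $\|b_m\|_s+\|V_m\|_s\le C\|F_m\|_s$. In the new coordinates $\partial/\partial z_j$ is a vector field with bounded coefficients. Hence $\|F_{m+1}\|_{s'}\le C(s-s')^{-1}\|F_m\|_s$ for $s'<s$. Going from $s=2$ to $s=1$ in $m$ equal steps gives $\|F_m\|_1\le C(Cm)^m$.
\end{proof}

Put $b^{[N]}=\sum_{m<N}b_m\lambda^{-m}$ and $V^{[N]}=\sum_{m<N}V_m\lambda^{-m-1}$. Both are bounded when $\lambda\ge CN$, and
\begin{equation}\label{negl}
b^{[N]}J=\Delta+\dv_zV^{[N]}+\lambda g\cdot V^{[N]}-\lambda^{-N}F_N .
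\end{equation}
For $t=x$ and $J=\det\Psi_{yz}$ we get $b_0=1$. In this case \eqref{negl} says that $bJ/\Delta-1$ is a negligible amplitude in the sense of \cite{BBS}. So the $b_m$ are the coefficients constructed there, and we denote them by $b_m^\Psi$. The choice $t=y$, $J=1$ will be used in Section \ref{s:zeros}.

\subsection{The reproducing formula}

\begin{prop}\label{repro}
In Lemma \ref{amp} let $\Psi$ be hermitian, and let $N\ge1$, $\lambda\ge CN$. If $u$ is holomorphic in $\B$ and $|x|\le1/4$, then
\begin{multline*}
\Big|u(x)-(\lambda/\pi)^n\int\chi\, e^{\lambda(\Psi(x,\bar y)-\Phi(y))}\,b^{[N]}J\,u\,dV(y)\Big|\\
\le(CN/\lambda)^N\lambda^ne^{\lambda\Phi(x)/2}\int_\B|u|\,e^{-\lambda\Phi/2-\lambda|x-y|^2/5}\,dV(y),
\end{multline*}
where $b^{[N]}J$ is evaluated at $z=\bar y$.
\end{prop}

\begin{proof}
We insert \eqref{negl}. For the term $\Delta$ we use the homotopy of \cite{BBS}. Let $\theta_s=\theta(x,y,\bar y)+s(\bar y-\bar x)$ and
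\[
I(s)=(\lambda/\pi)^n\int\chi u\,e^{\lambda\theta_s\cdot(x-y)}\det(\theta_z+s)\,dV .
\]
Then $I(0)$ is the contribution of $\Delta$, and $I(s)\to u(x)$ as $s\to\infty$. The form $u(y)e^{\lambda\theta\cdot(x-y)}d\theta\wedge dy$ is closed. By Stokes' formula, $|I(0)-u(x)|$ is therefore at most
\[
C\lambda^n\int_0^\infty\!\!\int|d\chi|\,|u|\,\big|e^{\lambda(\Psi(x,\bar y)-\Phi(y))}\big|\,e^{-\lambda s|x-y|^2}(1+s)^{n-1}\,dV\,ds .
\]
On the support of $d\chi$ we have $|x-y|\ge1/4$. By \eqref{gauss} we get the asserted bound with $Ce^{-c\lambda}$ in place of $(CN/\lambda)^N$. This suffices, since $e^{-c\lambda}\le(N/c\lambda)^N$.

The two terms containing $V^{[N]}$ give $\chi$ times the $\bar y$-divergence of $ue^{\lambda(\Psi(x,\bar y)-\Phi(y))}V^{[N]}$. An integration by parts produces another integral over the support of $d\chi$, which is bounded in the same way. The last term is estimated directly by \eqref{gauss} and Lemma \ref{amp}.
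\end{proof}

\subsection{Analytic models for smooth metrics}\label{s:models}
Let $\sigma\ge1$ and $\mu\ge1$ be real numbers. A \emph{model of order $\sigma$ and size $\mu$} for $\phi$ at $p$ is a hermitian holomorphic function $\psi(x,z)$ on $|x-p|,|z-\bar p|<1/\mu$, with third derivatives bounded by $\mu$, such that $h(y)=\phi(y)-\psi(y,\bar y)$ satisfies
\[
|D^ih(y)|\le\mu^\sigma|y-p|^{\sigma+2-i},\qquad i=0,1,2,\quad|y-p|<1/\mu .
\]
A model remains one if the size is increased or the order is lowered. Taylor's formula, the chain rule and Cauchy's estimates give the following facts.
\begin{itemize}
\item[(M1)] If $\phi\in C^{q+2}$ and $|p|\le1$, the polarized Taylor polynomial of degree $q+1$ is a model of order $q$ and size $C\mu_q$.
\item[(M2)] A change of chart and frame multiplies the size by at most $C$.
\item[(M3)] If $\phi$ is smooth and has a model of order $\sigma$ and size $\mu$ at $p$, then $|\partial^\alpha\phi(p)|\le\alpha!(C\mu)^{|\alpha|-2}$ for $3\le|\alpha|<\sigma+2$.
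\end{itemize}

Given a model, we \emph{normalize} at $p$. That is, we make an affine change of coordinates and multiply the frame by the exponential of a quadratic polynomial, so that $p=0$ and $\psi=x\cdot z+O(|\zeta|^3)$. For $r\le c/\mu$ we then \emph{rescale}:
\[
\Psi(x,z)=r^{-2}\psi(rx,rz),\qquad\tilde\phi(y)=r^{-2}\phi(ry),\qquad\lambda=kr^2 .
\]
Now $\Psi$ satisfies \eqref{flat}, and on $\B$
\begin{equation}\label{close}
|\tilde\phi-\Phi|\le\eps_0|y|^{\sigma+2},\qquad|D^2(\tilde\phi-\Phi)|\le\eps_0|y|^\sigma .
\end{equation}
The coefficients of $\psi$ are given by $b_m^\Psi(x,z)=r^{2m}b_m^\psi(rx,rz)$. Hence
\begin{equation}\label{bm}
|b_m^\psi|\le(Cm\mu^2)^m\qquad\text{for } m\ge1 \text{ and } |x-p|,|z-\bar p|\le c/\mu .
\end{equation}

The next lemma passes from holomorphic approximation back to derivatives. Part (a) is the two-constants theorem.

\begin{lem}\label{tele}
\textup{(a)} Let $F$ be holomorphic on $|\zeta|<s$ in $\C^d$. If $|F|\le A$, and $|F|\le A\eta$ at real points, then $|F|\le A\eta^{1/3}$ for $|\zeta|\le s/4$.

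\textup{(b)} Let $f$ be smooth near $0\in\R^d$, let $s_i\downarrow0$ with $s_{i+1}\ge s_i/4$, and let $\eta_i$ be nonincreasing. Suppose that $F_i$ is holomorphic on $|\zeta|<s_i$, with $|F_i|\le A$, and with $|F_i-f|\le A\eta_i$ at real points. Then
\[
|\partial^\alpha f(0)|/\alpha!\le AC^{|\alpha|+1}\Big(s_0^{-|\alpha|}+\sum_{i\ge0}\eta_i^{1/3}s_i^{-|\alpha|}\Big).
\]
\end{lem}

\begin{proof}
(a) Take $s=1$ and $\zeta=a+ib$, and restrict $F$ to the disc $w\mapsto a+wb/(2|b|)$, $|w|<1$. In the upper half disc the diameter has harmonic measure at least $1-\frac4\pi\arctan\frac12>\frac13$ at $w=2i|b|$.

(b) We may assume that the sum converges. Apply (a) and Cauchy's estimates to $F_{i+1}-F_i$ and add up. It remains to see that $\partial^\alpha F_i(0)\to\partial^\alpha f(0)$. This follows from the same estimates applied to $F_i-Q$, where $Q$ is the Taylor polynomial of $f$ of degree $3|\alpha|$.
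\end{proof}

\section{The global kernel}

We use two standard estimates, valid for positively curved metrics of class $C^2$. The first is the submean inequality for a holomorphic section,
\begin{equation}\label{mean}
|u(y)|_{k\phi}\le Ck^{n/2}\|u\|_{L^2(\B(y,k^{-1/2}))}.
\end{equation}
It implies $|K_k|_{k\phi}\le Ck^n$. The second is H\"ormander's estimate \cite{H}: for $k\ge C$ and any smooth section $f$,
\begin{equation}\label{horm}
\|f-P_kf\|\le Ck^{-1/2}\|\dbar f\| .
\end{equation}
(Solve the $\dbar$-equation with a fixed smooth K\"ahler form. The norms are equivalent, and $f-P_kf$ is the minimal solution.) Write $K_x=K_k(\cdot,x)$. If $u$ is holomorphic near the support of a cut-off function $\chi_0$, and $\chi_0$ is constant on $\B(x,k^{-1/2})$, the two estimates combine to
\begin{equation}\label{both}
|(\chi_0u)(x)-(\chi_0u,K_x)|_{k\phi}\le Ck^{(n-1)/2}\|u\,\dbar\chi_0\| .
\end{equation}

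\begin{thm}\label{main}
Let $\phi$ be a positively curved metric of class $C^2$, with a model $\psi$ of order $\sigma$ and size $\mu$ at $p$. Let $k\ge C\sigma\mu^2$ and $|x-p|\le\sqrt{\sigma/k}$. Then for $|y-p|\le c/\mu$
\[
\Big|K_k(x,y)-(k/\pi)^ne^{k\psi(x,\bar y)}\sum_{2m<\sigma}b_m^\psi(x,\bar y)k^{-m}\Big|_{k\phi}\le k^n\Big(\frac{C\sigma\mu^2}{k}\Big)^{\sigma/2}.
\]
For all other $y\in X$, $|K_k(x,y)|_{k\phi}$ satisfies the same bound.
\end{thm}

\begin{proof}
Normalize, and rescale with $r=c/\mu$. Then $\lambda\ge C\sigma$, $\lambda|x|^2\le C\sigma$, and we may assume $|x|\le1/32$. Let $N=\lceil\sigma/2\rceil$, and let $\mathcal E$ denote any quantity of the form $(C\sigma/\lambda)^{\sigma/2}$. Both $(CN/\lambda)^N$ and $C^\sigma\lambda^ne^{-c\lambda}$ are at most $\mathcal E$. With $t=x$ and $J=\det\Psi_{yz}$, define the holomorphic function $\widetilde K$ on $\B$ by
\[
\overline{\widetilde K(y)}=(k/\pi)^ne^{\lambda\Psi(x,\bar y)}b^{[N]}(x,\bar y).
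\]

For $u\in H^0(X,L^k)$, the scalar product $(u,\chi\widetilde K)$ is the integral term in Proposition \ref{repro} with the additional factor
\[
w=e^{\lambda(\Phi-\tilde\phi)}\det(\tilde\phi_{i\bar j})/J .
\]
By \eqref{close}, $|w-1|\le C(1+\lambda|y|^2)|y|^\sigma e^{\eps_0\lambda|y|^2}$. We also have
\[
e^{-\lambda|x-y|^2/5}\le C^\sigma e^{-\lambda|y|^2/10},\qquad(1+\lambda|y|^2)|y|^\sigma e^{-\lambda|y|^2/40}\le\mathcal E .
\]
Using \eqref{close} again to replace $\Phi$ by $\tilde\phi$, we obtain
\[
|u(x)-(u,\chi\widetilde K)|\,e^{-\lambda\tilde\phi(x)/2}\le\mathcal E\lambda^n\int_\B|u|e^{-\lambda\tilde\phi/2-\lambda|y|^2/20}dV\le\mathcal Ek^{n/2}\|u\| .
\]
Hence $\|K_x-P_k(\chi\widetilde K)\|\le\mathcal Ek^{n/2}e^{\lambda\tilde\phi(x)/2}$.

By \eqref{gauss} and \eqref{close},
\begin{equation}\label{tail}
|\widetilde K(y)|\,e^{-\lambda(\tilde\phi(x)+\tilde\phi(y))/2}\le C^\sigma k^ne^{-c\lambda|y|^2}.
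\end{equation}
So \eqref{horm} gives the same bound for $\|\chi\widetilde K-P_k(\chi\widetilde K)\|$, and therefore
\[
\|K_x-\chi\widetilde K\|\le\mathcal Ek^{n/2}e^{\lambda\tilde\phi(x)/2}.
\]
For $|y|\le1/4$ we apply \eqref{mean} to $K_x-\widetilde K$ and get the first assertion. Outside any fixed ball around $0$, \eqref{tail} shows that $K_x$ itself has norm at most $\mathcal Ek^{n/2}e^{\lambda\tilde\phi(x)/2}$. Then \eqref{mean} gives the second assertion.
\end{proof}

Both kernels in the theorem are holomorphic in $(x,\bar y)$, so Cauchy's estimates also bound the derivatives of their difference. For smooth $\phi$, uniqueness of asymptotic expansions shows that $b_m^\psi(p,\bar p)=b_m(p)$ when $2m<\sigma$.

\begin{cor}\label{upper}
If $\phi$ is smooth, then $R_N\le(CN\mu_{2N}^2)^N$ for all $N\ge1$.
\end{cor}

\begin{proof}
For $k\ge CN\mu_{2N}^2$ use (M1) and the theorem with $\sigma=2N$. For smaller $k$ use $B_k\le C$ and \eqref{bm}.
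\end{proof}

Now let $\phi$ be smooth but not analytic, so that $\mu_q\to\infty$. The function $H(r)=\min_q(\mu_qr)^q$ is positive, continuous and strictly increasing for $r>0$. Moreover $H(1)\ge1$, and $H(r)=O(r^\infty)$ as $r\to0$. So \eqref{rk} has a unique solution $r_k$. It decreases to $0$, while
\[
\Lambda_k:=kr_k^2=-\log H(r_k)
\]
increases. We have $\Lambda_k/\log k\to\infty$, as one sees by treating the cases $r_k\ge k^{-1/4}$ and $r_k<k^{-1/4}$ separately.

\begin{cor}\label{opt}
There are $\delta>0$ and integers $q=q_k$ with the following property. Let $|x|\le1$, and let $\psi$ be the polarized Taylor polynomial of $\phi$ at $x$ of degree $q+1$. For large $k$ and $|x-y|\le\delta r_k$,
\[
(\pi/k)^nK_k(x,y)e^{-k\psi(x,\bar y)}=\sum_{2m<q}b^\psi_m(x,\bar y)k^{-m}+O(e^{-\delta\Lambda_k})=1+O(1/k).
\]
\end{cor}

\begin{proof}
Let $q'$ realize the minimum in \eqref{rk}, and put $q=\min(q',\lfloor c_1\Lambda_k\rfloor)$ with $c_1$ small. Then $\mu_qr_k\le1$. Considering the two possible values of $q$, we find
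\begin{equation}\label{small}
(Cq\mu_q^2/k)^{q/2}\le e^{-q}(\mu_qr_k)^q\le e^{-c\Lambda_k}.
\end{equation}
Since $|e^{k\psi(x,\bar y)}|_{k\phi}\ge e^{-C\delta^2\Lambda_k}$, the first equality follows from (M1) and Theorem \ref{main}.

For the second, normalize at $x$ and rescale with $r=cr_k$. Let $\Psi'$ be obtained in the same way from the Taylor polynomial of degree $7$. If $c$ is small, both $\Psi$ and $\Psi'$ are within $\eps_0/2$ of $x\cdot z$ for $|\zeta|<40\sqrt n$. At real points both differ from $\tilde\phi$ by $O(r^6)$; for $\Psi$ this follows from \eqref{small}. By Lemma \ref{tele}(a), $\Psi-\Psi'=O(r^2)$ on $D(10)$.

Apply Lemma \ref{amp} to $\Psi'+\tau(\Psi-\Psi')$ for $|\tau|\le cr^{-2}$, and use the Schwarz lemma in $\tau$. This gives $|b_m^\Psi-b_m^{\Psi'}|\le r^2(Cm)^m$ for $m\ge1$. Since $\Psi'$ comes from a model of bounded size, \eqref{bm} gives $|b_m^{\Psi'}|\le r^{2m}(Cm)^m$. For $c_1$ small it follows that $\sum_{2\le2m<q}|b_m^\Psi|\lambda^{-m}\le Cr^2/\lambda=C/k$.
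\end{proof}

\begin{rem}
For a class of metrics with a logarithmically convex majorant $M$, the radius in \cite[Conjecture 1.6]{HX1} is the solution of $\inf_NM(N)r^N=e^{-kr^2}$. For $\phi$ in that class $\mu_q\le CM(q)^{1/q}$, so $r_k$ is at least a constant times this radius. Corollary \ref{opt} is thus the conjectured formula, with a constant factor in the radius and with a truncated Taylor series as the extension of $\phi$. The analytic and Gevrey cases were known \cite{RSV,De,XX}.
\end{rem}

\section{The remainder on the diagonal}

\begin{thm}\label{converse}
For every smooth positively curved metric there is a constant $C$ such that
\[
C^{-1}\mu_{2N-1}\le\nu_N\le C\mu_{2N}\qquad\text{for all }N\ge1 .
\]
\end{thm}

The right inequality is Corollary \ref{upper}. We prove the left one in two steps. Letting $k\to\infty$ in the definition of $R_m$ shows that $|b_m|\le R_m$.

\subsection{The Borel transform}

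\begin{prop}\label{rough}
For all $q\ge1$ we have $\mu_q\le C\nu_{27q}$.
\end{prop}

\begin{proof}
Let $\nu=\nu_{27q}$. Move a given point $p$ to $0$, and change the frame so that $\phi(0)=0$ and $d\phi(0)=0$. Put
\[
\varphi(x)=\nu^2\phi(x/\nu),\qquad a_m(x)=\nu^{-2m}b_m(x/\nu),\qquad\lambda=k/\nu^2,
\]
and $\mathcal K_\lambda(\zeta)=(\pi/k)^nK_k(x/\nu,\bar z/\nu)$. This function is holomorphic for $|\zeta|<1$, and $|\mathcal K_\lambda|\le Ce^{C\lambda|\zeta|^2}$. For $N\le27q$ we have at real points
\begin{equation}\label{hyp}
\Big|e^{-\lambda\varphi}\mathcal K_\lambda-\sum_{m<N}a_m\lambda^{-m}\Big|\le N!\lambda^{-N},\qquad|a_m|\le m!\quad(m<N).
\end{equation}
We study the smooth function
\[
T_N(x,t)=\sum_{m<N}a_m(x)\frac{(\varphi(x)-t)^{m+1}}{(m+1)!},\qquad(x,t)\in\R^{2n+1},
\]
which vanishes on the graph of $\varphi$.

Let $0<\eps\le c$. Choose $\ell\in\nu^{-2}\mathbb N$ with $1/\eps\le\ell\le2/\eps$, and put $\lambda_i=(2N+i)\ell$ for $0\le i\le2N$. Lagrange interpolation gives numbers $c_i$ such that $\sum c_iQ(\lambda_i)$ is the coefficient of $\lambda^N$ in $Q$ whenever $\deg Q\le2N$. On $|\lambda|=N\ell$ the $i$th Lagrange polynomial is at most $(5N)^{2N}/(i!(2N-i)!)$. Hence $\sum|c_i|\le C^N(N\ell)^{-N}$. The function
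\[
F(\zeta,t)=\sum_ic_i\lambda_i^{N-1}e^{-\lambda_it}\mathcal K_{\lambda_i}(\zeta)
\]
is holomorphic, and $|F|\le C^N$ for $|(\zeta,t)|<\eps^2$.

At the real points of this ball, $\tau=\varphi(x)-t$ satisfies $|\lambda_i\tau|\le CN\eps$. By \eqref{hyp} and Taylor's formula for $e^{\lambda\tau}$, we have for $\lambda=\lambda_i$
\[
\lambda^{N-1}e^{-\lambda t}\mathcal K_\lambda=\Big(\sum_{j\le N}\frac{(\lambda\tau)^j}{j!}\Big)\Big(\sum_{m<N}a_m\lambda^{N-1-m}\Big)+O\big((C\eps)^N\lambda^{N-1}\big).
\]
The product is a polynomial in $\lambda$ of degree less than $2N$, and its coefficient of $\lambda^N$ is $T_N$. So $|F-T_N|\le(C\eps)^N$ at real points.

Let $1\le l\le q+2$ and $N=9l$. Apply Lemma \ref{tele}(b) with $\eps_i=c2^{-i}$, $s_i=\eps_i^2$, $\eta_i=\eps_i^N$ and $A=C^N$. Since $\eta_i^{1/3}s_i^{-l}=\eps_i^l$, the Taylor coefficients of degree $l$ of $T_{9l}$ at $0$ are at most $C^l$. As $\tau(0)=0$, these coefficients are the same for all $T_N$ with $N\ge l$.

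Let $T$ be the Taylor polynomial of degree $q+2$ of $T_{q+2}$. It is bounded on a fixed complex ball, uniformly in $q$, and $T(0)=0$, $\partial_tT(0)=-1$. By the implicit function theorem, $T(\zeta,t)=0$ has a holomorphic solution $t(\zeta)$ with $t(0)=0$ and $|t|\le1$ on a fixed ball. Since $T(x,\varphi(x))=O(|x|^{q+3})$, this solution has the same $(q+2)$-jet as $\varphi$. Cauchy's estimates give $|\partial^\alpha\phi(p)|\le\alpha!\,C^{|\alpha|}\nu^{|\alpha|-2}$ for $3\le|\alpha|\le q+2$.
\end{proof}

\subsection{The remaining derivatives}

\begin{proof}[Proof of Theorem \ref{converse}]
By enlarging $C$ we may assume that $N\ge54$. Put $\nu=\nu_N$, $\sigma=2N-\frac12$ and $q=\lfloor N/27\rfloor\ge N/54$. By Proposition \ref{rough}, $\mu_q\le C\nu$.

Let $\mu$ be the infimum of the sizes for which $\phi$ has a model of order $\sigma$ at every point $|p|\le1$ of every chart. By (M2) there are models of size $C\mu$ at all points $|p|\le2$. So $\mu_{2N-1}\le C\mu$ by (M3). We suppose that $\mu/\nu$ exceeds a large constant, independent of $N$, and construct models of size $\mu/2$. This contradiction will prove the theorem.

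\smallskip
\emph{Claim.} Let $\eta>0$. If $\mu/\nu\ge C(\eta)$, then for $|p|\le3/2$ and $0<s\le4/\mu$ there is a polynomial $Q_s$ of degree at most $4N$ with
\begin{equation}\label{claim}
|\phi-Q_s|\le\eta^Ns^2(\mu s)^\sigma\quad\text{on }\B(p,s).
\end{equation}
For $s=4/\mu$ it is the Taylor polynomial of degree $q+1$.
\smallskip

Let $\psi$ be a model of size $C\mu$ at $p$, and put $h=\phi-\psi(y,\bar y)$. Suppose first that $\eps=\mu s\le\eps_1$, with $\eps_1$ small. Put $k_i=(N+i)\lfloor1/(4s^2)\rfloor$ for $0\le i\le N$, and $c_i=\prod_{j\ne i}k_i/(k_i-k_j)$. Then
\[
\sum c_i=1,\qquad\sum c_ik_i^{-l}=0\quad(1\le l\le N),\qquad\sum|c_i|\le C^N .
\]
On the complex ball of radius $s$ around $(p,\bar p)$ consider the holomorphic function
\[
F=\sum_ic_ik_i^{-1}(\pi/k_i)^nK_{k_i}(x,\bar z)e^{-k_i\psi(x,z)} .
\]
Theorem \ref{main} applies on this ball, and there $|e^{k_i\psi}|_{k_i\phi}\ge C^{-N}$. The terms $b_m^\psi k_i^{-m-1}$, $m<N$, cancel in the sum. Hence $|F|\le C^Ns^2\eps^\sigma$.

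At real points $F=\sum c_ik_i^{-1}e^{k_ih}B_{k_i}$. Here $|h|\le s^2(C\eps)^\sigma$, so $|k_ih|\le1$, and
\[
k_i^{-1}e^{k_ih}B_{k_i}=k_i^{-1}B_{k_i}+hB_{k_i}+O(k_ih^2).
\]
Insert the expansion of $B_{k_i}$. Its remainder is at most $R_Nk_i^{-N}\le(C\nu s)^{2N}$, so
\[
|F-h|\le C^Ns^2\big((\nu s)^{2N}+\eps^{2\sigma}\big).
\]
Let $\delta$ be small, and let $Q_{\delta s}$ be the Taylor polynomial of degree $4N$ of $\psi+F$. By Cauchy's estimates for $\psi$ and $F$,
\[
|\phi-Q_{\delta s}|\le C^Ns^2\eps^\sigma\big(\delta^{4N}+(\nu/\mu)^{2N}+\eps_1^N\big)\quad\text{on }\B(p,\delta s).
\]
Now $(\delta s)^2(\mu\delta s)^\sigma\ge\delta^{3N}s^2\eps^\sigma$. Choosing first $\delta$, then $\eps_1$ and $\nu/\mu$ small, we get \eqref{claim} for all radii up to $\delta\eps_1/\mu$.

For $\delta\eps_1\le\mu s\le4$ we use the Taylor polynomial of degree $q+1$. Its error is at most $s^2(C\nu s)^q\le s^2(C\nu/\mu)^{N/54}$. This is below $\eta^Ns^2(\delta\eps_1)^{2N}$ when $\nu/\mu$ is small, and the claim is proved.

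Let $s_i=2^{2-i}/\mu$. By Bernstein's inequality, a polynomial of degree $4N$ that is bounded by $1$ on the real unit ball has coefficients at most $C^N$. So the coefficients of degree $l$ of $Q_{s_{i+1}}-Q_{s_i}$ at $p$ are at most
\[
(C\eta)^N\mu^\sigma s_i^{\sigma+2-l}.
\]
Since $|\sigma+2-l|\ge1/2$, these bounds are geometric sequences. For $l\le2N+1$ we sum them over the small scales, and for $l\ge2N+2$ over the large ones. We find that the parts of degree at most $2N+1$ of the $Q_{s_i}$ converge to a polynomial $T_p$ with
\begin{equation}\label{tp}
|\phi-T_p|\le(C\eta)^N\mu^\sigma|y-p|^{\sigma+2},\qquad|y-p|\le4/\mu .
\end{equation}
Thus $T_p$ is the Taylor polynomial of degree $2N+1$. Its coefficients of degree $l\ge3$ are at most $(C\nu)^{l-2}+(C\eta)^N\mu^{l-2}$. So for $\eta$ and $\nu/\mu$ small, its polarization has third derivatives below $\mu/2$ within distance $2/\mu$.

Finally let $|p|\le1$ and $|y-p|=s\le2/\mu$. By \eqref{tp}, $|T_y-T_p|\le(C\eta)^N\mu^\sigma s^{\sigma+2}$ on $\B(y,s)$. Hence for $i\le2$
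\[
|D^i(\phi-T_p)(y)|=|D^i(T_y-T_p)(y)|\le(C\eta)^N\mu^\sigma s^{\sigma+2-i}\le(\mu/2)^\sigma s^{\sigma+2-i},
\]
if $\eta$ is small. So $T_p$ gives a model of size $\mu/2$.
\end{proof}

\begin{cor}
Let $M_j\ge1$ be a sequence with $M_j^{1/j}$ nondecreasing and $M_{j+1}\le C^jM_j$. A smooth positively curved metric satisfies $|\partial^\alpha\phi|\le C^{|\alpha|+1}\alpha!\,M_{|\alpha|}$ for some $C$ and all $\alpha$ if and only if $R_N\le C^NN!\,M_{2N}$ for some $C$ and all $N$.
\end{cor}

\begin{proof}
The first condition means $\mu_q\le CM_q^{1/q}$, and the second means $\nu_N\le CM_{2N}^{1/2N}$. Now use Theorem \ref{converse} and the inequality $M_{j+1}^{1/(j+1)}\le CM_j^{1/j}$.
\end{proof}

\section{The zeros of the kernel}\label{s:zeros}

\begin{thm}\label{zeros}
Let $\phi$ be smooth, positively curved and not real analytic. Let $d_k$ be the infimum of $d(x,y)$ over the zeros of $K_k$. Then
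\[
0<\liminf_{k\to\infty}d_k/r_k<\infty .
\]
\end{thm}

At a zero with $d(x,y)\le Cr_k$, a kernel bounded below by $ck^ne^{-Ckd(x,y)^2}$ misses $K_k$ by at least $k^ne^{-C'\Lambda_k}$. So neither the range nor the exponent in Corollary \ref{opt} can be improved by more than a constant factor.

The proof uses an approximate identity. Let $\varrho$ be a Schwartz function on $\R^{2n}$ whose Fourier transform is supported in the unit ball and equals $1$ for $|\xi|\le1/2$. For $\delta>0$ put
\[
\kappa(y)=(\delta\lambda)^{2n}\varrho(\delta\lambda y)e^{-\lambda|y|^2}.
\]
Clearly $\int|\kappa||y|^jdV\le C_j\lambda^{-j/2}$ for $j\ge0$.

\begin{lem}\label{kappa}
Fix $\delta,s\in(0,1)$. There is $c>0$ such that, for large $\lambda$, every holomorphic $F$ on $|\zeta|<2s$ satisfies
\[
\Big|F(0)-\int_{|y|<s}\kappa F\,dV\Big|\le e^{-c\lambda}\sup|F| .
\]
\end{lem}

\begin{proof}
Assume $|F|\le1$. Let $Q$ be the Taylor polynomial of $F$ of degree $N=\lfloor\delta'\lambda\rfloor$, where $\delta'$ is small compared with $s^2$ and $s\delta$. Then $|F-Q|\le2^{-N}$ for $|y|\le s$, and $|Q(\zeta)|\le(N+1)e^{N|\zeta|/2s}$ everywhere. Up to an exponentially small error, we may therefore replace the integral by $\int_{\R^{2n}}\kappa Q\,dV$.

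Let $f=Qe^{-\lambda|y|^2}$. Shifting the contour by $-i\xi/2\lambda$ gives $|\hat f(\xi)|\le C(N+1)e^{-|\xi|^2/8\lambda}$ for $|\xi|\ge\delta\lambda/2$. The lemma follows from
\[
\int\kappa Q\,dV-Q(0)=(2\pi)^{-2n}\int\big(\hat\varrho(-\xi/\delta\lambda)-1\big)\hat f(\xi)\,d\xi .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{zeros}]
The lower bound is contained in Corollary \ref{opt}. For the upper bound, suppose that $K_k(x,y)\ne0$ whenever $d(x,y)\le\rho_k:=Ar_k$ and $k$ is large. Below, $C$ and $c$ do not depend on $A$, although the meaning of ``$k$ large'' does. All estimates are uniform in the base point.

Fix a real analytic volume form $dV_0$ on $X$, and put $W_k=B_k\omega_n/dV_0$. For large $k$ these functions are bounded in $C^\infty$ and bounded away from $0$. We shall approximate them by holomorphic functions.

\smallskip
\emph{Step 1: an analytic weight with almost the same kernel.}
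Normalize at a point $p$ so that $\phi=|y|^2+O(|y|^3)$, and rescale with $r=c\rho_k$ and $\lambda=kr^2$. If $c$ is small we can write
\[
K_k(x,\bar z)=(k/\pi)^ne^{\lambda\Psi(x,z)},\qquad|\zeta|<80\sqrt n,
\]
with $\Psi$ holomorphic and hermitian. We have $\Re\Psi\le C$, and $\Phi=\tilde\phi+\lambda^{-1}\log B_k=|y|^2+o(1)$. The Borel--Carath\'eodory inequality and Lemma \ref{tele}(a) give
\begin{equation}\label{o1}
\Psi=x\cdot z+o(1)\quad\text{on }D(10).
\end{equation}
In the rescaled coordinates
\[
(k/\pi)^ne^{-k\phi}\omega_n=(\lambda/\pi)^ne^{-\lambda\Phi}W\,dV,\qquad W=vW_k,
\]
where $v$ is the density of $dV_0$ in the normalized coordinates. The function $v$ is analytic and bounded above and below.

Apply Lemma \ref{amp} with $t=y$, $J=1$ and $N=\lfloor c\lambda\rfloor$. Write $a=b^{[N]}$, so that $a=1+o(1)$, and put $E=W-a$. Compare Proposition \ref{repro} with \eqref{both}. For bounded holomorphic $u$ on $\B$ and $|x|\le1/4$ this gives
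\begin{equation}\label{weak}
\Big|\int\chi\,e^{\lambda(\Psi(x,\bar y)-\Phi(y))}uE\,dV\Big|\le e^{\lambda\Phi(x)/2-c\lambda}\sup|u| .
\end{equation}

Let $f$ be another bounded holomorphic function on $\B$. Put $\chi_1(y)=\chi(4y)$ and $f_1=P_k(\chi_1f)$. By \eqref{horm}, $\int_\B|f-f_1|^2e^{-\lambda\Phi}dV\le e^{-c\lambda}\sup|f|^2$. Moreover
\[
\overline{f_1(y)}=(\lambda/\pi)^n\int\chi_1(x)\overline{f(x)}\,e^{\lambda(\Psi(x,\bar y)-\Phi(x))}W(x)\,dV(x).
\]
Integrating \eqref{weak} in $x$, we conclude that
\[
\Big|\int\chi\,u\bar f\,e^{-\lambda\Phi}E\,dV\Big|\le e^{-c\lambda}\sup|u|\sup|f| .
\]
For $G$ holomorphic on $D(2)$, expand $Ge^{\lambda(\Psi-y\cdot z)}$ in a power series. By \eqref{o1} the sum of the absolute values of its coefficients is at most $e^{o(\lambda)}\sup|G|$. Applying the last estimate to the monomials gives
\begin{equation}\label{test}
\Big|\int\chi\,G(y,\bar y)e^{-\lambda|y|^2}E\,dV\Big|\le e^{-c_0\lambda}\sup_{D(2)}|G|
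\end{equation}
for some $c_0>0$.

\smallskip
\emph{Step 2: a pointwise inequality.}
For $|y_0|\le\delta$ we can write $\kappa(y-y_0)=G(y,\bar y)e^{-\lambda|y|^2}$, with $G$ entire and $|G|\le C\lambda^{2n}e^{C\delta\lambda}$ on $D(2)$. Fix $\delta\le1/8$ with $C\delta<c_0/2$. Then \eqref{test} shows that
\[
\int_{\B(y_0,s)}\kappa(y-y_0)E\,dV=O(e^{-c\lambda})
\]
for any fixed $s\le1/8$. Suppose that $W=F+S$ on $\B(y_0,s)$, where $F$ is holomorphic and $|F|\le e^{o(\lambda)}$ on the complex ball of radius $2s$. Lemma \ref{kappa}, applied to $F-a$, gives
\begin{equation}\label{point}
|E(y_0)|\le e^{-c\lambda}+|S(y_0)|+\int_{\B(y_0,s)}|\kappa(y-y_0)|\,|S|\,dV .
\end{equation}

\smallskip
\emph{Step 3: comparison of three powers.}
Write $a_{k,p}=a/v$. Let $e_k$ be the supremum of $|W_k-a_{k,p}|$ over all $p$ and over the rescaled ball $|y|\le\delta$. Taking for $F$ in \eqref{point} a Taylor polynomial of $W$ at $y_0$, we get $e_k=O(k^{-\infty})$.

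To improve this we use the identity
\[
W_k=Q\,W_{2k}^2/W_{3k},\qquad Q=B_kB_{3k}/B_{2k}^2 .
\]
The weights $e^{-k\phi}$ cancel in $Q$, which is a constant multiple of $K_kK_{3k}/K_{2k}^2$. So $Q$ extends holomorphically. Since $\rho_{3k}\ge\rho_k/\sqrt3$, the estimate \eqref{o1} for $k$, $2k$ and $3k$ shows that $|Q|\le e^{o(\lambda)}$ on $D(5)$. At real points $Q$ is bounded.

Let $p'$ be the point with coordinate $y_0$. In \eqref{point} take $F=vQ\,a_{2k,p'}^2/a_{3k,p'}$ and a small fixed $s$. Then $|S|\le C(e_{2k}+e_{3k})$, and so
\[
e_k\le e^{-ck\rho_k^2}+C(e_{2k}+e_{3k}).
\]
Thus $e_k^*=\sup_{j\ge k}e_j$ satisfies $e^*_k\le e^{-ck\rho_k^2}+Ce^*_{2k}$. We iterate this inequality. Since $e_k^*=O(k^{-\infty})$, the last term tends to $0$. Since $k\rho_k^2$ increases and $k\rho_k^2/\log k\to\infty$, the resulting series gives $e_k\le e^{-ck\rho_k^2}$, with a smaller $c$.

\smallskip
\emph{Step 4: conclusion.}
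In the original chart and frame we have, on the diagonal,
\[
\phi=\frac1k\log\frac{K_{2k}W_k}{2^nK_kW_{2k}} .
\]
Replace $W_k$ and $W_{2k}$ by $a_{k,p}$ and $a_{2k,p}$. We obtain a holomorphic function on the complex ball of radius $c\rho_k$ around $p$. It is bounded by $C$, and it is within $e^{-ck\rho_k^2}$ of $\phi$ at real points. Lemma \ref{tele}(b), along the sequence $k=2^ik_0$, gives for $|\alpha|=q+2$
\begin{equation}\label{final}
|\partial^\alpha\phi(p)|/\alpha!\le C_A^{q+2}+C^{q+2}\sum_ke^{-ck\rho_k^2}\rho_k^{-q-2},
\end{equation}
where only $C_A$ depends on $A$. If $cA^2\ge2$, then $e^{-ck\rho_k^2}\le e^{-\Lambda_k}(\mu_qr_k)^q$ by \eqref{rk}. The series $\sum_kr_k^{-2}e^{-\Lambda_k}$ converges. Hence for $A$ large the right side of \eqref{final} is at most $C_A^{q+2}+\frac12\mu_q^q$, for all $q$.

Since $\mu_q\to\infty$, there are arbitrarily large $q$ with $\mu_q>\mu_{q-1}$. For these, the supremum of the left side of \eqref{final} equals $\mu_q^q$. So $\mu_q^q\le2C_A^{q+2}$, which contradicts $\mu_q\to\infty$.
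\end{proof}

\begin{rem}
The proof of \eqref{final} used only that $\rho_k\downarrow0$, that $k\rho_k^2$ increases, and that $k\rho_k^2/\log k\to\infty$. Take $\rho_k=ck^{-(s-1)/(2s-1)}$ with $s>1$. Together with Theorem \ref{main}, this shows that $\phi\in G^s$ if and only if $d_k\ge ck^{-(s-1)/(2s-1)}$ for some $c>0$ and all large $k$.
\end{rem}

\section{Decay away from the diagonal}

We say that $K_k$ \emph{decays exponentially} if for every $\delta>0$ there are $C,c>0$ such that $|K_k(x,y)|_{k\phi}\le Ce^{-ck}$ for all $k$ and all $d(x,y)\ge\delta$. The \emph{singular set} of a smooth metric is the complement of the largest open set where it is real analytic.

\begin{thm}\label{zel}
\textup{(a)} Let $\phi$ be smooth and positively curved. If its singular set is totally disconnected, then $K_k$ decays exponentially.

\textup{(b)} If $L$ is ample, every compact set $\Sigma\subset X$ is the singular set of a smooth positively curved metric on $L$.

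\textup{(c)} If $\Sigma$ is a single point, the metric can be chosen so that
\[
|K_k(x,y)|_{k\phi}\le Ck^ne^{-ckd(x,y)^2}\qquad\text{for all }k\text{ and all }x,y\in X .
\]
\end{thm}

So Zelditch's conjecture fails, even with the Gaussian bound that holds for analytic metrics. By (a) and (b), a counterexample can be singular on a Cantor set of nearly full volume.

\begin{proof}
(a) Let $\Sigma$ be the singular set, and let $Z$ be a compact set disjoint from $\Sigma$. At the points of $Z$ the polarization of $\phi$ is a model of every order, of a fixed size. We may take this size as large as we like. Theorem \ref{main} with $\sigma=ck$ gives
\begin{equation}\label{shell}
|K_k(w,y)|_{k\phi}\le Ce^{-ck}\qquad\text{for }w\in Z,\ d(w,y)\ge\delta .
\end{equation}

By compactness it suffices to prove an exponential bound near each pair $x\ne y$. If $x$ or $y$ lies outside $\Sigma$, this is \eqref{shell}. Otherwise a relatively open and closed subset of $\Sigma$ separates them. So there is a smooth $\chi_0$, with $0\le\chi_0\le1$, that vanishes near $x$, equals $1$ near $y$, and is locally constant near $\Sigma$. Apply \eqref{both} to $u=K_x$, and \eqref{shell} with $Z=\operatorname{supp}d\chi_0$. We get
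\[
\int\chi_0\,|K_k(\cdot,x)|^2_{k\phi}\,\omega_n\le Ce^{-ck}.
\]
Now \eqref{mean} at $y$ gives the bound, uniformly for nearby pairs.

(b) Embed $X$ in projective space by a power of $L$, with homogeneous coordinates $\xi(x)$. Let $\phi_0$ be the real analytic metric on $L$ induced by the Fubini--Study metric. Put
\[
f_p(x)=1-\frac{|\langle\xi(x),\xi(p)\rangle|^2}{|\xi(x)|^2|\xi(p)|^2},\qquad\eta_p=e^{-1/f_p}.
\]
The function $f_p$ is real analytic and comparable to $d(x,p)^2$. The $\eta_p$ form a bounded family in $C^\infty(X)$. Each $\eta_p$ is flat at $p$, and hence not analytic there.

Let $t=d(x,p)>0$. Since $|df_p(x)|\le Ct$, the polarization of $f_p$ satisfies $\Re(1/f_p)\ge c/t^2$ on the complex ball of radius $ct$ around $x$. So $\eta_p$ extends holomorphically to that ball, with
\begin{equation}\label{eta}
|\eta_p|\le e^{-c/t^2}\le Ct^3 .
\end{equation}

Choose a finite or infinite sequence $p_j$ that is dense in $\Sigma$, and let $\phi=\phi_0+\sum\eps_j\eta_{p_j}$ with $(\eps_j)$ real and small in $\ell^1$. This metric is smooth and positively curved, and by \eqref{eta} it is analytic outside $\Sigma$. For fixed $i$, the sequences for which it is analytic near $p_i$ form a proper subspace of $\ell^1$. This subspace is a countable union of closed sets, defined by bounds on all derivatives on a ball around $p_i$. By Baire's theorem we can avoid all these subspaces. The singular set then contains every $p_i$, and so equals $\Sigma$.

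(c) Take $\phi=\phi_0+\eps\eta_p$ with $\eps>0$ small, and let $d=d(x,y)$. By symmetry we may assume that $d(x,p)\ge d/2$. By \eqref{eta}, the polarization of $\phi$ is a model at $x$ of every order and of size $C/d$. If $C$ is large, the second part of Theorem \ref{main} applies to $y$ and gives
\[
|K_k(x,y)|_{k\phi}\le k^n\big(C\sigma/(kd^2)\big)^{\sigma/2}\qquad\text{for }1\le\sigma\le ckd^2 .
\]
Choose $\sigma=ckd^2$ with $c$ small. If this number is less than $1$, use $|K_k|_{k\phi}\le Ck^n$ instead.
\end{proof}

\begin{rem}
Three points are not settled here. The two sides of \eqref{two} differ by one derivative. Theorem \ref{zeros} produces zeros only for infinitely many $k$. Finally, the counterexamples above are analytic on a dense open set, and we do not know whether exponential decay is possible for a nowhere analytic metric.
\end{rem}

\end{document}
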